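# Optimal Hölder–Brascamp–Lieb communication bounds in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christ, Demmel, Knight, Scanlon and Yelick proved a communication lower bound for loop nests with affine subscripts, and showed that its exponent $s_{\rm HBL}$ is computable. We compute this exponent exactly, together with a tiling that attains the bound, in polynomially many arithmetic operations. In the Turing model the exponent can be computed in randomized polynomial time, and computing it is equivalent to polynomial identity testing. The same holds for membership in Brascamp–Lieb polytopes, whose complexity was open. We also sharpen the communication bound to a two-sided estimate valid for all loop lengths.

## 1. Introduction

### 1.1 Setting

Let $\phi=(\phi_1,\dots,\phi_m)$ be linear maps $\phi_j:\mathbb F^d\to\mathbb F^{d_j}$. For $s\in\mathbb R^m_{\ge0}$ and a subspace $V\subseteq\mathbb F^d$, put
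$$\delta_s(V)=\dim V-\sum_j s_j\dim\phi_j(V).$$
We say that $V$ *violates* $s$ if $\delta_s(V)>0$. Define
$$\mathcal P(\phi)=\{s\ge0:\ \delta_s(V)\le0\text{ for all }V\},\qquad s_{\rm HBL}(\phi)=\min_{s\in\mathcal P(\phi)}\sum_j s_j ,$$
where $\min\emptyset=\infty$.

For integer matrices and $\mathbb F=\mathbb Q$, Christ et al. [1, Theorem 3.2, Proposition 3.3] proved that $s\in\mathcal P(\phi)$ if and only if
$$|E|\le\prod_j|\phi_j(E)|^{s_j}\qquad\text{for all finite nonempty }E\subset\mathbb Z^d. \tag{1}$$
They deduced that a large loop nest with iteration space $\mathcal Z$, subscripts $\phi_j$ and fast memory of size $M$ must move $\Omega(|\mathcal Z|/M^{s_{\rm HBL}-1})$ words [1, Theorem 4.1]. They also showed that $\mathcal P(\phi)$ is computable, by a search with no running-time bound [1, Theorem 5.1].

For surjective real maps, the *Brascamp–Lieb polytope* is $\mathrm{BL}(\phi)=\{s\in\mathcal P(\phi):\sum_j s_jd_j=d\}$. It is the set of exponents for which the Brascamp–Lieb constant is finite [4].

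A *shape* is a basis $v_1,\dots,v_d$ of $\mathbb F^d$ with real numbers $x_1\ge\dots\ge x_d\ge0$. Put $|x|=\sum_l x_l$ and $x_{d+1}=0$. For a linear map $\psi$, put
$$\rho_\psi=\max\Big\{\sum_{l\in I}x_l:\ (\psi v_l)_{l\in I}\text{ independent}\Big\}=\sum_l(x_l-x_{l+1})\dim\psi\langle v_1,\dots,v_l\rangle. \tag{2}$$
The second equality is the greedy algorithm for matroids. For integer $v_l$, the tile $\{\sum a_lv_l: a_l\in\mathbb Z,\ 0\le a_l<M^{x_l}\}$ has $\Theta(M^{|x|})$ points, and its image under $\psi$ has $\Theta(M^{\rho_\psi})$ points. A shape is *optimal* if $\rho_{\phi_j}\le1$ for all $j$ and $|x|=s_{\rm HBL}$.

### 1.2 Best previous results

- Garg, Gurvits, Oliveira and Wigderson [10] test membership in $\mathrm{BL}(\phi)$ in time polynomial in the common denominator of $s$. This is exponential in the input length.
- Membership up to distance $\varepsilon$ can be tested in time polynomial in $1/\varepsilon$ [5, 12].
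- Exact polynomial-time algorithms were known in special cases, notably for maps of rank one [3] and rank two [13].
- Hirai [12, §4.2] (August 2026) records that it is unknown whether general membership is NP-hard or polynomial-time solvable. He decides whether $\mathrm{BL}(\phi)\neq\emptyset$ in $O(d^{2d+7}m^3)$ arithmetic operations.
- Iwamasa, Oki and Soma [16] find maximum-weight subrepresentations of acyclic quivers in pseudo-polynomial time. They test semistability in strongly polynomial time when all maps have rank one.
- Franks, Soma and Goemans [9] point out that it was unknown whether violating subspaces can be taken to have polynomial bit size.
- Demmel and Rusciano [6] proved that optimal shapes exist, so the bound of [1] is tight for long loops. Their construction needs the constraints of $\mathcal P(\phi)$ as input.
- Dinh and Demmel [8] obtained tight bounds for all loop lengths when the $\phi_j$ are coordinate projections.

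### 1.3 New results

*Field operations* are $+,-,\times,\div$ and zero tests. Rational weights are written in binary.

**Theorem 1 (arithmetic complexity).** Let $\mathbb F$ be finite or of characteristic zero. The following problems have deterministic algorithms using polynomially many field operations and bit operations.

(a) Given $\phi$ and rational $s\ge0$, find a subspace maximizing $\delta_s$. The bound on the number of field operations does not depend on $s$.

(b) Given $\phi$ and rational $c\ge0$, find $\min\{c\cdot s:s\in\mathcal P(\phi)\}$. If it is finite, also find a shape with $\rho_{\phi_j}\le c_j$ for all $j$ and $|x|$ equal to this minimum.

Taking $c=(1,\dots,1)$ gives $s_{\rm HBL}$ and an optimal shape.

Let PIT be the problem of deciding whether a straight-line program over $+,-,\times$, starting from $1$, outputs $0$. It is polynomial-time equivalent to identity testing for general arithmetic circuits over $\mathbb Z$ [2].

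**Theorem 2 (bit complexity).** Let the $\phi_j$ be integer matrices.

(a) Membership in $\mathcal P(\phi)$ and membership in $\mathrm{BL}(\phi)$ are in RP. A randomized polynomial-time algorithm outputs a number that is never below the minimum in Theorem 1(b), and equals it with probability at least $1/2$.

(b) Membership in $\mathcal P(\phi)$, membership in $\mathrm{BL}(\phi)$, and computing $s_{\rm HBL}$ are each equivalent to PIT under deterministic polynomial-time Turing reductions. This remains true for matrices with entries in $\{0,\pm1\}$.

(c) For every $q$ there are examples of the following two kinds, with $d,m=O(q)$ and entries in $\{0,\pm1\}$.

- A vector $s$ with $O(q)$-bit entries is violated by exactly one subspace. Every integer spanning set of this subspace has an entry of absolute value at least $2^{2^q}$.
- The exponent $s_{\rm HBL}$ is finite, and every optimal shape with integer vectors has an entry of absolute value at least $2^{2^q}$.

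By (a), the computed communication bound is always valid, and after repetition it is optimal with high probability. By (b), removing the randomness is exactly as hard as derandomizing PIT, which would imply circuit lower bounds [17]. By (c), the subspaces and shapes of Theorem 1 cannot in general be written out in binary in polynomial time.

The last theorem uses the execution model of [1, §4], recalled in Section 6. Let $\mathcal Z=\prod_{i=1}^d\{1,\dots,L_i\}$, and let $\pi_1,\dots,\pi_d$ be the coordinate functionals. Put
$$F(\mu)=\min\Big\{\mu^{\sum_j s_j}\prod_iL_i^{t_i}:\ (s,t)\in\mathcal P(\phi_1,\dots,\phi_m,\pi_1,\dots,\pi_d)\Big\}.$$

**Theorem 3 (tight communication bound).** For all integer subscripts $\phi$, all $L_i\ge1$ and all $M\ge m$, the minimum number of words moved is
$$\Theta\big(\mu|\mathcal Z|/F(\mu)\big),\qquad \mu=\min\big(M,\ \max_j|\phi_j(\mathcal Z)|\big).$$
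The implied constants depend only on $\phi$.

Theorem 3 combines the ideas of [6] and [8], and removes the restriction in each. Given $\mu$ and the $L_i$ rounded to powers of two, Theorems 1 and 2 compute $\log_2F(\mu)$.

Theorem 1 is the main step. Its outline follows the strongly polynomial flow algorithms of Tardos and Orlin [18, 20]: round the weights, solve the rounded problem, and contract. The new ingredient, Lemma 7, turns an operator that *approximately* preserves the optimal subspaces, in the sense of rank, into operators that preserve them *exactly*. We do not optimize the degree of the polynomial bounds.

## 2. Maximum-weight submodules

An *instance* consists of:

- a space $X=X_1\oplus\dots\oplus X_k$ of dimension $n$, where zero parts are always discarded;
- a subalgebra $\mathcal A\subseteq\operatorname{End}X$ containing the projections $e_i$ onto the parts;
- a weight vector $\theta\in\mathbb Q^k$.

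Maps $X_i\to X_j$ are extended by zero to $X$, and we write $\mathcal A_{ji}=e_j\mathcal Ae_i$. A basis of $\mathcal A$ can be computed from generators by adjoining products until the span stabilizes. We therefore assume that a basis is given.

A *submodule* is an $\mathcal A$-invariant subspace $U$. It splits as $\bigoplus_i U_i$ with $U_i\subseteq X_i$. Its weight is $\theta(U)=\sum_i\theta_i\dim U_i$. A *$\theta$-maximizer* is a submodule of maximum weight. Subrepresentations of a quiver representation, with or without cycles, are a special case.

**Theorem 4.** A $\theta$-maximizer can be found deterministically with $n^{O(1)}$ field operations and polynomially many bit operations.

We use two known results.

**Noncommutative rank** (Ivanyos, Qiao and Subrahmanyam [15], main theorem and its corollary for small fields). Let a linear space $\mathcal B\subseteq\operatorname{Hom}(P,Q)$ be given by a basis. With polynomially many field operations one finds a polynomially bounded integer $r\ge1$, a map $T\in\mathcal B\otimes M_r(\mathbb F)$ and a subspace $Y\subseteq P$ such that
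$$\dim\ker T\le r(\dim Y-\dim\mathcal BY). \tag{3}$$
Here $\mathcal BY$ is the span of all $By$ with $B\in\mathcal B$ and $y\in Y$. The result is stated in [15] for square matrices. The rectangular case follows by padding with zeros and projecting $Y$ to $P$.

**Wedderburn's theorem.** A finite-dimensional associative algebra spanned by nilpotent elements is nilpotent. (Otherwise, over the algebraic closure, it has a full matrix algebra as a quotient. That quotient cannot be spanned by matrices of trace zero.)

### 2.1 Small weights

For $w\in\mathbb Z^k$ and a submodule $U$, put
$$P_r(U)=\bigoplus_{w_i>0}U_i\otimes\mathbb F^{rw_i},\qquad Q_r(U)=\bigoplus_{w_j<0}U_j\otimes\mathbb F^{r|w_j|}.$$
Then $\dim P_r(U)-\dim Q_r(U)=r\,w(U)$.

A map $T:P_r(X)\to Q_r(X)$ is a matrix whose entries are maps $X_i\to X_j$. We say that $T$ is *over $\mathcal A$* if all these entries lie in $\mathcal A$. In that case $TP_r(U)\subseteq Q_r(U)$ for every submodule $U$.

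The next lemma is the known reduction to noncommutative rank [7, 10, 14, 16]. We include the proof because we also need the map $T$.

**Lemma 5.** With $(n+\|w\|_\infty)^{O(1)}$ field operations one finds a $w$-maximizer $U$, an integer $r\le(n+\|w\|_\infty)^{O(1)}$, and a map $T:P_r(X)\to Q_r(X)$ over $\mathcal A$ with $\dim\ker T=r\,w(U)$.

*Proof.* Let $\mathcal B$ be the space of maps $P_1(X)\to Q_1(X)$ over $\mathcal A$, and obtain $r,T,Y$ as in (3). Every submodule $U'$ satisfies $r\,w(U')\le\dim\ker T$, because $TP_r(U')\subseteq Q_r(U')$.

For $w_i>0$, let $Y_i\subseteq X_i$ be the sum of the projections of $Y$ to the $w_i$ copies of $X_i$. Let $U=\mathcal A\sum_iY_i$. Then $Y\subseteq P_1(U)$. Using matrices with a single nonzero entry, we also get $Q_1(U)\subseteq\mathcal BY$. Hence
$$r\,w(U)\ge r(\dim Y-\dim\mathcal BY)\ge\dim\ker T.\qquad\square$$

The following monotonicity property is standard.

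**Lemma 6.** If $\alpha_i<\beta_i$ for all $i$, then every $\alpha$-maximizer $U$ is contained in every $\beta$-maximizer $V$.

*Proof.* Let
$$\eta_i=\dim U_i-\dim(U_i\cap V_i)=\dim(U_i+V_i)-\dim V_i\ge0.$$
Comparing $U$ with $U\cap V$ gives $\alpha\cdot\eta\ge0$. Comparing $V$ with $U+V$ gives $\beta\cdot\eta\le0$. So $(\beta-\alpha)\cdot\eta\le0$, and $\eta=0$. $\square$

### 2.2 From approximate to exact invariance

**Lemma 7.** Let $S:Y\otimes K'\to Z\otimes K$ be a linear map and $\tau\ge1$ an integer. With a number of field operations polynomial in $\tau$ and the dimensions, one finds a subspace $\mathcal C\subseteq\operatorname{Hom}(Y,Z)$ with two properties.

(i) Suppose that $Y_0\subseteq Y$ and $Z_0\subseteq Z$ are subspaces, and that the map $Y_0\otimes K'\to(Z/Z_0)\otimes K$ induced by $S$ has rank less than $\tau$. Then $\mathcal CY_0\subseteq Z_0$.

(ii) $S=S'+E$, where $S'\in\mathcal C\otimes\operatorname{Hom}(K',K)$ and $\operatorname{rank}E\le\tau\dim Y(\dim Z)^2$.

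*Proof.* View $S$ as an element of $\operatorname{Hom}(Y,Z)\otimes\operatorname{Hom}(K',K)$. For $\lambda\in\Lambda:=\operatorname{Hom}(Y,Z)^*$, let
$$S(\lambda)=(\lambda\otimes1)S\in\operatorname{Hom}(K',K).$$

Consider the instance $\Lambda\oplus K$ with weights $(\tau,-1)$. Its algebra is generated by the two projections and the maps $\lambda\mapsto S(\lambda)u$, where $u$ runs over a basis of $K'$. Its submodules are the spaces $\Lambda_0\oplus W$ such that $\operatorname{im}S(\lambda)\subseteq W$ for all $\lambda\in\Lambda_0$.

Find a maximizer $\Lambda_0\oplus W$ by Lemma 5. Comparison with the zero submodule gives
$$\dim W\le\tau\dim\Lambda_0\le\tau\dim Y\dim Z.$$
Moreover, $\Lambda_0$ contains every $\lambda$ with $\operatorname{rank}S(\lambda)<\tau$. Otherwise, adjoining $\lambda$ to $\Lambda_0$ and $\operatorname{im}S(\lambda)$ to $W$ would increase the weight. Let $\mathcal C$ be the annihilator of $\Lambda_0$.

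For (i), take $y\in Y_0$ and $\xi\in Z^*$ vanishing on $Z_0$, and define $\lambda(B)=\xi(By)$. The map $S(\lambda)$ factors through the induced map in (i), so its rank is less than $\tau$. Thus $\lambda\in\Lambda_0$, and $\xi(Cy)=0$ for every $C\in\mathcal C$. This proves (i).

For (ii), let $\pi$ be a projection of $K$ onto $W$. Put $E=(1\otimes\pi)S$ and $S'=S-E$. The image of $E$ lies in $Z\otimes W$, which gives the rank bound. For $\lambda\in\Lambda_0$ we have $S'(\lambda)=(1-\pi)S(\lambda)=0$. Hence $S'\in\mathcal C\otimes\operatorname{Hom}(K',K)$. $\square$

### 2.3 Contraction

**Lemma 8.** Suppose that $i\ne j$, $a\in\mathcal A_{ji}$, $b\in\mathcal A_{ij}$, and $ba$ is not nilpotent. Then there is an instance of smaller dimension and a weight-preserving bijection between the submodules of the two instances. Both are computable with $n^{O(1)}$ field operations. Each new weight is an old weight or $\theta_i+\theta_j$.

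*Proof.* Take the Fitting decompositions $X_i=X_i'\oplus X_i''$ for $ba$ and $X_j=X_j'\oplus X_j''$ for $ab$. Here
$$X_i'=\operatorname{im}(ba)^n,\qquad X_j'=\operatorname{im}(ab)^n,$$
and $X_i'',X_j''$ are the corresponding kernels. The four projections are polynomials in $ba$ on $X_i$ or in $ab$ on $X_j$, so they lie in $\mathcal A$.

The restrictions $a:X_i'\to X_j'$ and $b:X_j'\to X_i'$ are injective. Therefore $X_j'\ne0$, and for every submodule $U$,
$$\dim(U\cap X_j')=\dim(U\cap X_i'),\qquad U\cap X_j'=a(U\cap X_i'). \tag{4}$$

Let $e\in\mathcal A$ be the identity minus the projection onto $X_j'$. The new instance is $eX$ with algebra $e\mathcal Ae$. Its parts $X_i',X_i'',X_j''$ have weights $\theta_i+\theta_j,\ \theta_i,\ \theta_j$. The other parts are unchanged.

By (4), $eU$ has the same weight as $U$, and $\mathcal A(eU)=U$. Conversely, if $V$ is a submodule of the new instance, then $e(\mathcal AV)=(e\mathcal Ae)V=V$. So $U\mapsto eU$ and $V\mapsto\mathcal AV$ are inverse bijections. $\square$

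### 2.4 Proof of Theorem 4

If $n=0$ or $\theta=0$, return $0$. Otherwise we reduce to one instance of smaller dimension.

**Step 1: round the weights.** Let $N=6n^4$ and
$$\vartheta=N\theta/\|\theta\|_\infty,\qquad w_i=\lceil\vartheta_i\rceil-1.$$
Thus $w_i<\vartheta_i\le w_i+1$. By Lemma 5, find a $w$-maximizer $U^-$ together with its $r$ and $T$. Also find a maximizer $U^+$ for the weights $w_i+2$.

By Lemma 6, every $\theta$-maximizer lies between $U^-$ and $U^+$. If $U^-\ne0$ or $U^+\ne X$, recurse on the induced instance $U^+/U^-$ and return the preimage of the answer.

Now assume that $U^-=0$ and $U^+=X$. Then $T$ is injective, and $w(X)+2n\ge0$. Write $\omega_+=\dim P_1(X)$ and $\omega_-=\dim Q_1(X)$, so that $\omega_+\ge\omega_--2n$. Since some $|w_i|\ge N-1$, we have $\max(\omega_+,\omega_-)\ge N-1$. Hence
$$\omega_+\ge N-1-2n\ge3n^4. \tag{5}$$

**Step 2: enlarge the algebra.** Choose any linear map $S:Q_r(X)\to P_r(X)$ with $ST=I$. For $w_i>0>w_j$, it has a block
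$$S_{ij}:X_j\otimes\mathbb F^{r|w_j|}\to X_i\otimes\mathbb F^{rw_i}.$$
Apply Lemma 7 to each block with $\tau=rn+1$, obtaining $\mathcal C_{ij}\subseteq\operatorname{Hom}(X_j,X_i)$. Let $\mathcal A'$ be the algebra generated by $\mathcal A$ and all the $\mathcal C_{ij}$.

We claim that $\mathcal A'$ and $\mathcal A$ have the same $\theta$-maximizers. Let $U$ be a $\theta$-maximizer for $\mathcal A$. Then
$$w(U)\ge\vartheta(U)-n\ge-n.$$
Since $T$ is injective, $TP_r(U)$ has codimension $-r\,w(U)\le rn$ in $Q_r(U)$. The map $S$ sends $TP_r(U)$ into $P_r(U)$. So the induced map
$$Q_r(U)\to P_r(X)/P_r(U)$$
has rank at most $rn<\tau$, and so does each of its blocks. Lemma 7(i) gives $\mathcal C_{ij}U_j\subseteq U_i$. Thus $U$ is an $\mathcal A'$-submodule. Every $\mathcal A'$-submodule is an $\mathcal A$-submodule, so the claim follows.

**Step 3: find a contraction.** Put $n_i=\dim X_i$. Adding the decompositions from Lemma 7(ii) gives $S=S'+E$, where all entries of $S'$ lie in $\mathcal A'$ and
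$$\operatorname{rank}E\le\tau\sum_{i,j}n_i^2n_j\le2rn^4<r\omega_+=\dim P_r(X).$$
The strict inequality follows from (5). So $ET$ has a nonzero kernel. Therefore $S'T=I-ET$ has eigenvalue $1$ and is not nilpotent.

Let $e_+=\sum_{w_i>0}e_i$ and $e_-=\sum_{w_j<0}e_j$. Let $\mathcal J$ be the linear span of $e_+\mathcal A'e_-\mathcal A'e_+$. It is closed under multiplication and contains every entry of $S'T$. Hence $\mathcal J$ is not nilpotent.

The algebra $\mathcal J$ is spanned by at most $n^4$ products $ba$, where $a$ runs over a basis of $\mathcal A'_{ji}$, $b$ runs over a basis of $\mathcal A'_{i'j}$, and $w_i,w_{i'}>0>w_j$. By Wedderburn's theorem, one of these products is not nilpotent. We find it by testing them all. It has $i'=i$, since otherwise $(ba)^2=0$.

Apply Lemma 8 to $\mathcal A'$ with this pair $a,b$. Recurse on the smaller instance and lift the answer.

**Cost.** There are at most $n$ levels of recursion. Every call to Lemma 5 has dimension and weights bounded by $n^{O(1)}$, and all other field computations are linear algebra. The weights keep a common denominator, and $\|\theta\|_\infty$ at most doubles at each level. So their bit lengths stay polynomial. $\square$

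## 3. Proof of Theorem 1

**(a)** Use the instance $\mathbb F^d\oplus\bigoplus_j\mathbb F^{d_j}$, with algebra generated by the projections and the $\phi_j$, and weights $(1,-s_1,\dots,-s_m)$. Its submodules are the spaces $V\oplus\bigoplus_jW_j$ with $W_j\supseteq\phi_j(V)$. Since $s\ge0$, the first component of a maximizer maximizes $\delta_s$. Apply Theorem 4.

For (b) we need an efficient form of the uncrossing used in [6]. The change of basis below is standard; compare [12].

**Lemma 9.** Given finitely many subspaces $V_a$ and numbers $y_a\ge0$, there is a shape with
$$|x|=\sum_ay_a\dim V_a,\qquad \rho_\psi\le\sum_ay_a\dim\psi(V_a)\quad\text{for every linear map }\psi.$$
For rational $y_a$, it can be found with polynomially many field and bit operations.

*Proof.* Start with $x=0$ and insert the pairs $(V,y)$ one at a time. For each $l$ such that $V\cap\langle v_1,\dots,v_l\rangle$ contains a vector outside $\langle v_1,\dots,v_{l-1}\rangle$, replace $v_l$ by such a vector. The flag is unchanged, so by (2) every $\rho_\psi$ is unchanged.

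The replacement vectors form a basis of $V$. Add $y$ to their numbers $x_l$ and reorder. This increases $|x|$ by $y\dim V$. An independent set in (2) contains at most $\dim\psi(V)$ of these indices, so $\rho_\psi$ increases by at most $y\dim\psi(V)$. $\square$

**(b)** The polyhedron $\mathcal P(\phi)$ is defined by inequalities with coefficients in $\{0,\dots,d\}$, and part (a) is a separation oracle for it. By the equivalence of separation and optimization [11, Theorem 6.4.9], polynomially many oracle calls either detect emptiness or find $\min c\cdot s$.

Let $\mathcal P'\supseteq\mathcal P(\phi)$ be defined by $s\ge0$ and the inequalities of the subspaces $V_a$ returned during this run. Every oracle answer in the run is also correct for $\mathcal P'$. So the minimum over $\mathcal P'$ is the same.

Solving the dual of this explicit linear program gives $y_a\ge0$ with
$$\sum_ay_a\dim\phi_j(V_a)\le c_j,\qquad \sum_ay_a\dim V_a=\min c\cdot s. \tag{6}$$
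Now apply Lemma 9. $\square$

## 4. The upper bounds in Theorem 2

Run either algorithm of Theorem 1 over $\mathbb Q$. After each call to the noncommutative-rank algorithm, verify its answer, including (3), by Gaussian elimination. Our correctness proof uses only the validity of these answers.

The verified run is also a valid run over $\mathbb R$. So $\mathcal P(\phi)$ is the same over $\mathbb Q$ and $\mathbb R$, and membership in $\mathrm{BL}(\phi)$ reduces to membership in $\mathcal P(\phi)$.

**Reduction to PIT.** Represent each field element of the run as an unreduced fraction. All numerators and denominators are gates of one straight-line program, which we build as the run proceeds. Its length is at most some $t$, a fixed polynomial in the input length. Each zero test is one PIT query. Thus all three problems in Theorem 2(b) reduce to PIT.

**Proof of Theorem 2(a).** We reduce modulo a random prime, as in [19]. First, for every prime $p$,
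$$\mathcal P(\phi\bmod p)\subseteq\mathcal P(\phi). \tag{7}$$
Indeed, for a subspace $V\subseteq\mathbb Q^d$, the group $V\cap\mathbb Z^d$ is a direct summand of $\mathbb Z^d$. Its reduction $\bar V$ therefore has dimension $\dim V$. Ranks cannot increase under reduction, so $\delta_s(\bar V)\ge\delta_s(V)$.

Next, each gate above has absolute value at most $2^{2^t}$. So at most $t2^t$ primes divide a nonzero gate. For any other prime $p$, the whole run reduces modulo $p$, and every zero test has the same outcome. The result is a run over $\mathbb F_p$ whose subroutine answers all pass verification. Hence the membership answer, or the minimum, is the same over $\mathbb F_p$ as over $\mathbb Q$.

The interval $[2^{3t},2^{3t+1}]$ contains $\Omega(2^{3t}/t)$ primes. Sample one uniformly by rejection, using a deterministic primality test, and run Theorem 1 over $\mathbb F_p$. If no prime is found in $O(t)$ attempts, answer "no" or $\infty$.

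This takes polynomial time. Taking $t$ above an absolute constant, the answer is exact with probability at least $1/2$. By (7), the error is one-sided. $\square$

## 5. The lower bounds in Theorem 2

Take a straight-line program of length $q$ with output $\zeta$. We encode it in four steps.

### Step 1: a submodule that evaluates the program

Following von Staudt's classical idea, represent a number $a$ by the line $\ell_a=\mathbb Q(1,a)$. We build spaces $X_1,\dots,X_k$, with $k=O(q)$ and $\dim X_v\le3$, and subspaces $U_v^*\subseteq X_v$. There are two kinds of step.

- An *image step* sets $U_v^*=AU_u^*$, for a map $A:X_u\to X_v$ with $u<v$.
- A *preimage step* sets $U_v^*=\bigcap A^{-1}(U_u^*)$, over at most two maps $A:X_v\to X_u$ with $u<v$.

Begin with $U_1^*=X_1=\mathbb Q$, a preimage step with no conditions. Its image under $t\mapsto(t,t)$ is $\ell_1$. Given $\ell_a$ and $\ell_b$, preimage steps produce
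$$\{(t,u,v):(t,u)\in\ell_a,\ (t,v)\in\ell_b\}=\mathbb Q(1,a,b),$$
$$\{(t,u,v):(t,u)\in\ell_a,\ (u,v)\in\ell_b\}=\mathbb Q(1,a,ab).$$
Image steps then give $\ell_{a\pm b}$ and $\ell_{ab}$. Finish with the preimage step
$$U_k^*=\{t\in\mathbb Q:(t,0)\in\ell_\zeta\}.$$
Every $U_v^*$ with $v<k$ is a line. The space $U_k^*$ is a line if $\zeta=0$, and is zero otherwise.

Let $\mathcal A$ be generated by the projections and the maps used above. Then $U^*=\bigoplus_v U_v^*$ is a submodule. Give preimage steps weight $\theta_v=4^{k-v}$ and image steps weight $\theta_v=-4^{k-v}$.

Let $U\ne U^*$ be a submodule, and let $v$ be the first index at which they differ. At an image step, $U_v\supsetneq U_v^*$. At a preimage step, $U_v\subsetneq U_v^*$. In both cases $U$ loses at least $4^{k-v}$ at index $v$. The later indices gain at most $3\sum_{u>v}4^{k-u}=4^{k-v}-1$. So
$$\theta(U)\le\theta(U^*)-1.$$
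Put $\theta^\circ=\sum_{v<k}\theta_v$. Then $\theta(U^*)=\theta^\circ+1$ if $\zeta=0$, and $\theta(U^*)=\theta^\circ$ otherwise.

### Step 2: moving the threshold to zero

Add a part $X_\infty=\mathbb Q$ of weight $-\theta^\circ$. Add a part $X_0=\mathbb Q$ whose weight makes the whole enlarged space have weight $0$. For $1\le v\le k$, add as generators all coordinate functionals $X_v\to X_\infty$ and all coordinate inclusions $X_0\to X_v$.

Call the enlarged space $X$, and let $n=\dim X$. Its submodules are $0$, $X$, and the spaces $U\oplus X_\infty$ for old submodules $U$. Their weights are $0$, $0$ and $\theta(U)-\theta^\circ$.

So a submodule of positive weight exists if and only if $\zeta=0$. In that case the only one is $U^*\oplus X_\infty$.

### Step 3: a Brascamp–Lieb datum

On $X\oplus X$, with variables $(x,y)$, consider the following pairs of maps to $X$:
$$\{x,\ y\},\qquad\{x,\ x+y\},\qquad\{y,\ x+y\},\qquad\{x,\ y+Ax\}.$$
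In the last pair, $A$ runs over all the generators, including the projections. Let $h$ be the number of pairs, and put
$$\Pi(V)=\sum_{\{\psi,\psi'\}}\big(\dim\psi(V)+\dim\psi'(V)-\dim V\big).$$
Each pair is jointly injective, so each summand is a nonnegative integer.

The first summand vanishes exactly when $V=U\oplus U'$ for subspaces $U,U'\subseteq X$. Given this, the next two vanish exactly when $U=U'$. The remaining ones then vanish exactly when $AU\subseteq U$ for all generators $A$. Thus $\Pi(V)=0$ if and only if $V=U\oplus U$ for a submodule $U$.

Let $D=2^b$ be the least power of two with $D\ge(2nh+1)(\|\theta\|_\infty+h)$. Write $D=Kh+\kappa$ with integers $K,\kappa$ and $\|\theta\|_\infty\le\kappa<\|\theta\|_\infty+h$. Then $K\ge2n\kappa$.

Define a datum $\phi$ and an exponent vector $\sigma$ as follows.

- Include both maps of every pair, keeping repetitions, each with exponent $K/D$.
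- For each part $X_v$, include $\chi_v(x,y)=e_vx\in X_v$, with exponent $(2\kappa-\theta_v)/D$.

All these maps are surjective and have entries in $\{0,\pm1\}$. All exponents lie in $(0,1)$, and $d,m,b=O(q)$. By construction,
$$D\,\delta_\sigma(V)=-K\,\Pi(V)+\kappa\dim V-\sum_v(2\kappa-\theta_v)\dim\chi_v(V).$$

If $\Pi(V)\ge1$, the right side is at most $-K+2n\kappa\le0$. If $V=U\oplus U$ for a submodule $U$, it equals $\theta(U)$. In particular $\delta_\sigma(X\oplus X)=0$, which is the condition $\sum_j\sigma_jd_j=d$. Therefore
$$\sigma\in\mathrm{BL}(\phi)\iff\sigma\in\mathcal P(\phi)\iff\zeta\ne0. \tag{8}$$
When $\zeta=0$, the only violating subspace is $V^*=(U^*\oplus X_\infty)^{\oplus2}$.

### Step 4: encoding $\sigma$ in $s_{\rm HBL}$

Write $\sigma_j=\sum_{l\in B_j}2^{-l}$ with $B_j\subseteq\{1,\dots,b\}$. Introduce nonnegative variables in $g=m+2b+1$ disjoint groups:
$$\{s_j,\bar s_j\}\ (1\le j\le m),\qquad\{t_l,\bar t_l\}\ (0\le l\le b),\qquad\{\alpha_l,\beta_l,\gamma_l\}\ (1\le l\le b).$$
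Let $\mathcal R$ consist of these groups together with the sets
$$\{\alpha_l,\bar t_l\},\quad\{\beta_l,\bar t_l\},\quad\{\gamma_l,t_{l-1}\}\quad(1\le l\le b),\qquad\{\bar s_j\}\cup\{t_l:l\in B_j\}\quad(1\le j\le m).$$
Call an assignment a *cover* if every set in $\mathcal R$ has sum at least $1$.

In a cover of total at most $g$, each group has sum exactly $1$. This forces $2t_l\le\alpha_l+\beta_l\le t_{l-1}$ and $t_0\le1$. Hence $t_l\le2^{-l}$, and so $s_j\le\sigma_j$.

There is also a cover $\hat\sigma$ of total $g$ with $s=\sigma$. Take $t_l=\alpha_l=\beta_l=2^{-l}$ and complete each group to sum $1$.

Define a datum $\Phi$ on $\mathbb Q^d\oplus\mathbb Q^{\mathcal R}$, with one map for each variable $z$:
$$\Phi_z(x,u)=\big(\phi_z(x),\ (u_R)_{R\ni z}\big).$$
Here $\phi_z=\phi_j$ if $z$ is the variable $s_j$, and $\phi_z=0$ otherwise. We claim that
$$s_{\rm HBL}(\Phi)\le g\iff\sigma\in\mathcal P(\phi). \tag{9}$$

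Suppose that a point of $\mathcal P(\Phi)$ has total at most $g$. Testing it on the coordinate lines of $\mathbb Q^{\mathcal R}$ shows that it is a cover, so $s\le\sigma$. Testing it on subspaces of $\mathbb Q^d$ shows that $s\in\mathcal P(\phi)$. Hence $\sigma\in\mathcal P(\phi)$.

For the converse, let $W$ be any subspace of $\mathbb Q^d\oplus\mathbb Q^{\mathcal R}$. Let $V$ be its projection to $\mathbb Q^d$, and let $W_0=W\cap\mathbb Q^{\mathcal R}$. Choose a set $I\subseteq\mathcal R$ of coordinates onto which $W_0$ projects bijectively. Then $\dim W=\dim V+|I|$, and
$$\dim\Phi_z(W)\ge\dim\phi_z(V)+\dim\Phi_z(W_0)\ge\dim\phi_z(V)+|\{R\in I:z\in R\}|.$$
Multiply by $\hat\sigma_z$ and sum over $z$. Since $\hat\sigma$ is a cover, we obtain
$$\delta_{\hat\sigma}(W)\le\delta_\sigma(V). \tag{10}$$
So $\sigma\in\mathcal P(\phi)$ implies $\hat\sigma\in\mathcal P(\Phi)$. This proves (9).

Equations (8) and (9), together with Section 4, prove Theorem 2(b).

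### Proof of Theorem 2(c)

Use the program that computes $a=2^{2^q}$ by repeated squaring and outputs $\zeta=a-a=0$. It has length $O(q)$.

The unique violating subspace $V^*$ projects onto $\ell_a$ in two of its coordinates. So every integer spanning set of $V^*$ contains a vector with an entry that is a nonzero multiple of $a$. This is the first assertion.

For the second, $s_{\rm HBL}(\Phi)$ is finite because the kernels of the $\Phi_z$ have zero intersection. It exceeds $g$ by (9). For an optimal shape, (2) gives
$$\sum_l(x_l-x_{l+1})\,\delta_{\hat\sigma}(\langle v_1,\dots,v_l\rangle)=|x|-\sum_z\hat\sigma_z\rho_{\Phi_z}\ge s_{\rm HBL}(\Phi)-g>0.$$
So some $\langle v_1,\dots,v_l\rangle$ violates $\hat\sigma$. By (10), its projection to $\mathbb Q^d$ is $V^*$, and the first assertion applies. $\square$

## 6. Proof of Theorem 3

The model is that of [1, §4]. Fast memory holds $M$ words and is empty at the start and at the end. Iterations are executed one at a time, in any order. Iteration $z$ accesses the entries $A_j(\phi_j(z))$ in fast memory, where each array $A_j$ is an injective map to addresses. Each stay of an entry in fast memory begins with a read or ends with a write. For the upper bound, an iteration needs no storage beyond its $m$ operands.

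All constants below depend only on $\phi$. Let $\Delta=\max_j|\phi_j(\mathcal Z)|$.

**Lower bound.** Consider an execution that moves $H$ words. Every accessed entry is read or written at least once, so $H\ge\Delta$. By (1), applied with the maps $\pi_i$ adjoined,
$$|E|\le F(\nu)\quad\text{whenever }E\subseteq\mathcal Z\text{ and }|\phi_j(E)|\le\nu\text{ for all }j. \tag{11}$$
If $M>\Delta$, then $\mu=\Delta$, and (11) gives $F(\mu)\ge|\mathcal Z|$. The bound follows.

Otherwise $\mu=M\le H$. Cut the execution into at most $2H/M$ segments, each with at most $M$ transfers. An entry used in a segment is present at its start, is present at its end, or is transferred during it. So there are at most $3M$ such entries.

By (11), a segment contains at most $F(3M)$ complete iterations. At most one iteration crosses each cut. Hence
$$|\mathcal Z|\le(2H/M)\,(F(3M)+1).$$
The minimum defining $F$ is attained at one of the finitely many vertices of a fixed polyhedron, so $F(3M)=O(F(M))$. Since $F\ge1$, the lower bound follows.

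**Upper bound.** Give each $\phi_j$ cost $\log_2\mu$ and each $\pi_i$ cost $\log_2L_i$. Linear programming duality, as in (6), and Lemma 9 give a shape with
$$2^{|x|}=F(\mu),\qquad2^{\rho_{\phi_j}}\le\mu,\qquad2^{\rho_{\pi_i}}\le L_i.$$
By (2), these conditions depend on the basis only through a list of ranks, and there are finitely many such lists. We may therefore take $v_1,\dots,v_d$ from a fixed finite collection of bases of integer vectors.

For a constant $\varepsilon\in(0,1]$ to be chosen, let
$$\mathcal T=\Big\{\sum_la_lv_l:\ a_l\in\mathbb Z,\ 0\le a_l<\varepsilon2^{x_l}\Big\}.$$
Then $|\mathcal T|\ge\varepsilon^dF(\mu)$.

Fix $j$, and let $I$ be the set of $l$ with $\phi_jv_l\notin\phi_j\langle v_1,\dots,v_{l-1}\rangle$. Then $\sum_{l\in I}x_l=\rho_{\phi_j}$. Each $\phi_jv_{l'}$ is a rational combination of the $\phi_jv_l$ with $l\in I$ and $l\le l'$. Since the $x_l$ are nonincreasing, every point of $\phi_j(\mathcal T)$ has the form
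$$C_0^{-1}\sum_{l\in I}b_l\,\phi_jv_l,\qquad b_l\in\mathbb Z,\quad|b_l|\le C\varepsilon2^{x_l},$$
for constants $C_0,C\ge1$.

The number of choices for $b_l$ is either $1$ or at most $3C\varepsilon2^{x_l}$. Taking $\varepsilon=1/(3Cm)$ gives $|\phi_j(\mathcal T)|\le\max(1,\mu/m)$. So any translate of $\mathcal T$ uses at most $\max(m,\mu)\le M$ entries. It can be executed with $O(\mu)$ transfers.

If $\pi_iv_l\ne0$, then $2^{x_l}\le2^{\rho_{\pi_i}}\le L_i$. So $\mathcal T$ has width $O(L_i)$ in coordinate $i$. Translates of $\mathcal T$ partition the lattice $\sum_l\mathbb Zv_l$, and hence, coset by coset, they partition $\mathbb Z^d$.

The translates that meet $\mathcal Z$ lie in a box with sides $O(L_i)$, so there are $O(|\mathcal Z|/F(\mu))$ of them. Executing their intersections with $\mathcal Z$ in turn moves $O(\mu|\mathcal Z|/F(\mu))$ words. $\square$
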